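\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\hn}{\hat\nu}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textbf{#1}}
\title{Periodic points and the measure of maximal entropy for generic rational maps of $\P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
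\begin{document}
\maketitle

\begin{abstract}
Let $f$ be any dominant rational map of $\P^k$ one of whose degrees $\lambda_s(f)$ exceeds all the others. We prove that, for $A$ outside a pluripolar subset of $\Aut(\P^k)$, the periodic points of $f\circ A$ equidistribute with an explicit exponential speed. Their limit is exponentially mixing of all orders and hyperbolic, and it is the only invariant measure of maximal entropy. In particular, $f\circ A$ satisfies the whole of Guedj's conjecture. Nothing is assumed about the indeterminacy set.

The main tool is to deform periodic orbits by changing $A$ at a few instants only. A lower bound for a discriminant and a length--area argument show that the orbits hardly move at the other instants.
\end{abstract}

\section{Introduction}
Consider a dominant rational map $f$ of $\P^k$, with indeterminacy set $I(f)$. One would like to know whether it has a measure of maximal entropy, whether that measure is unique, and how it is related to the periodic points. The expected answers depend on the degrees and the dynamical degrees
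$$\lambda_j(f):=\int_{\P^k}f^*\omega^j\wedge\omega^{k-j},\qquad d_j(f):=\lim_{n\to\infty}\lambda_j(f^n)^{1/n},$$
where $\omega$ is the Fubini--Study form. One has $\lambda_j(f^n)\le\lambda_j(f)^n$. Invariant measures will be probability measures with no mass on $I(f)$. Their entropy is at most the topological entropy, which is at most $\max_j\log d_j(f)$ by a theorem of Dinh and Sibony, valid on every projective manifold \cite{DS1}.

Suppose that $d_s(f)>d_j(f)$ for all $j\ne s$. Guedj's conjecture \cite{Gu} predicts a unique measure of maximal entropy $\log d_s(f)$. It should give no mass to hypersurfaces, be mixing and hyperbolic, and describe the distribution of the roughly $d_s(f)^n$ saddle points of period $n$.

The main obstacle is recurrence near $I(f)$. Bedford and Diller \cite{BD} controlled it for birational maps of $\P^2$ after replacing $f$ by $f_A:=f\circ A$, with $A$ outside a pluripolar subset of $\Aut(\P^2)$; see \cite{Du,DDG} for the later theory on surfaces. De Th\'elin and Vigny \cite{DV1} did the same for the birational maps of $\P^k$ with $\dim I(f)=k-s-1$ and $\dim I(f^{-1})=s-1$. Their measure is exponentially mixing \cite{V2,DV2}.

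Vigny \cite{V1} then considered any $f$ with a dominant degree $\lambda_s(f)$, $s<k$. For generic $A$ he built Green currents $T^\pm_{s,A}$ and their intersection. He showed that it is a hyperbolic invariant measure of maximal entropy if $\dim I(f)=k-s-1$ or if $I(f)$ lies in a hyperplane. Even in these cases, mixing required a further assumption, and uniqueness, periodic points and the finiteness of the exponents were left open.

Recently Luo and Zhou \cite{LZ} proved that a map of $\P^k$ with a dominant dynamical degree $d_s=\lambda_s$ has at most one \emph{adapted} measure of entropy $\log d_s$. Adapted means that the logarithm of the distance to the indeterminacy and critical sets is integrable. If such a measure exists, they show that it is Bernoulli and that the saddle points equidistribute towards it, with no speed. An exponential speed is known for holomorphic endomorphisms of $\P^k$ and for H\'enon maps of $\C^2$ \cite{DDK1,DDK2}; see \cite{FRL,GV} for dimension one.

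We remove the hypothesis on $I(f)$, obtain exponential speeds, and prove uniqueness among all invariant measures. Let $\Per_n$ be the set of isolated fixed points of $f_A^n$ whose orbit avoids $I(f_A)$.

\begin{Theorem}\label{main}
Let $f$ be a dominant rational map of $\P^k$ such that $\lambda:=\lambda_s(f)>\lambda_j(f)$ for all $j\neq s$. Put $\kappa:=\max_{j\ne s}\lambda_j(f)/\lambda$. For $A$ outside a pluripolar subset of $\Aut(\P^k)$, the map $f_A$ has an invariant measure $\nu_A$ with the following properties.
\begin{enumerate}
\item The set $\Per_n$ has exactly $\sum_{j}\lambda_j(f)^n$ elements. For $0<\alpha\le1$ and $\varphi\in\mathcal C^\alpha(\P^k)$,
$$\Big|\frac1{\lambda^{n}}\sum_{x\in\Per_n}\varphi(x)-\int\varphi\,d\nu_A\Big|\le C_A\,(n^2\kappa^{n/4})^\alpha\,\|\varphi\|_{\mathcal C^\alpha}.$$
\item If $0\le t_0<\dots<t_r$ and $n=\min(t_{i+1}-t_i)$, then
$$\Big|\int\prod_i\varphi_i\circ f_A^{t_i}\,d\nu_A-\prod_i\int\varphi_i\,d\nu_A\Big|\le C_{A,r}\,(n^2\kappa^{n/4})^\alpha\prod_i\|\varphi_i\|_{\mathcal C^\alpha}.$$
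The natural extension of $\nu_A$ is Bernoulli.
\item The measure $\nu_A$ is adapted, has maximal entropy $\log\lambda$, and gives no mass to proper analytic subsets. Its Lyapunov exponents $\chi_1\ge\dots\ge\chi_k$ are finite, and
$$\chi_s\ge\frac12\log\frac{\lambda}{\lambda_{s-1}(f)}>0,\qquad \chi_{s+1}\le\frac12\log\frac{\lambda_{s+1}(f)}{\lambda}<0\quad(\text{if }s<k).$$
\item Let $\eta>0$. For all but $o(\lambda^n)$ points of $\Per_n$, the eigenvalues $\alpha_i$ of $Df_A^n$, ordered by decreasing modulus, satisfy $|\frac1n\log|\alpha_i|-\chi_i|<\eta$. In particular, the hyperbolic points with $s$ expanding directions equidistribute towards $\nu_A$.
\item Every other invariant measure has entropy smaller than $\log\lambda$.
\end{enumerate}
Points 1 to 4 also hold for $A$ outside a pluripolar subset of $\Aff(\C^k)$, except that the count becomes $\lambda^n\le\#\Per_n\le\sum_j\lambda_j(f)^n$.
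\end{Theorem}

The measure $\nu_A$ is generically the measure $T^+_{s,A}\wedge T^-_{s,A}$ of \cite{V1} (Remark \ref{green}). The hypothesis on the degrees is necessary: without it, uniqueness fails on an open set of parameters (Remark \ref{sharp}). Once point 3 is known, the Bernoulli property and the last sentence of point 4 could also be deduced from \cite{LZ}; we give direct proofs.

Here is the method. From \cite{V1} we take the principle of proving an estimate for strongly diagonal $A$ and spreading it by plurisubharmonicity in $A$. We apply it to the Jacobians of the equations of periodic orbits, instead of super-potentials. We then cut an orbit at a few instants, where we move $A$ to a random automorphism. The Jacobian bound controls the start of this motion. A length--area estimate, in the tradition of \cite{Ly,BrD}, controls the rest. At the end, the pieces of orbit between the cuts are almost independent, and points 1 to 4 follow. For uniqueness, we use the same deformation to compare any measure of maximal entropy with these independent pieces. Pesin theory is unavailable for a measure that is not adapted, and we replace it by a volume argument.

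\medskip\noindent\textbf{Notations and preliminaries.}
We work with $g:=A\circ f$, which is conjugate to $f_A$ by $A$. We write $\lambda_j=\lambda_j(f)$, $\theta=\sqrt\kappa$ and
$$N_n=\sum_j\lambda_j^n\le\lambda^n(1+k\kappa^n).$$
The group $G=\Aut(\P^k)$ is Zariski open in the projective space $\P^\ell$ of matrices. The Fubini--Study form of $\P^\ell$ is $H$, and $\vol=H^\ell$ has mass $1$. Constants implied by $\lesssim$ never depend on lengths of orbits or on instants.

Fix a projective manifold $Y$ and a birational morphism $p:Y\to\P^k$, which is an isomorphism above $\P^k\setminus I(f)$, such that $q:=f\circ p$ is holomorphic. Thus $\lambda_j=\int_Yp^*\omega^{k-j}\wedge q^*\omega^j$. A projective embedding of $Y$ gives a K\"ahler form $\Omega$ and a distance $d$. On a product of copies of $Y$, we write $\Omega_t$ for the form $\Omega$ in the variable $y_t$. Choose a hypersurface $\{P=0\}\subset\P^k$ containing $I(f)$ and the critical set, and so large that $Z:=\{P\circ p=0\}$ contains a hyperplane section of $Y$.

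For an interval $J\subset\Z$, the set of \emph{chains} is
$$\Sigma_J:=\{y\in Y^J:\ p(y_{t+1})=Aq(y_t)\text{ whenever }t,t+1\in J\}.$$
The chains that avoid $Z$ form a subset $\Sigma_J^\circ$; they are orbits of $g$. For finite $J$, the first coordinate identifies $\Sigma^\circ_J$ with a dense Zariski open subset of $Y$. The shift on the compact space $\Sigma:=\Sigma_\Z$ is denoted by $S$.

Let $Q$ be the tautological quotient bundle of $\P^k$. The class of $wq(y)$ modulo $p(y')$ defines a section $\Xi(w,y,y')$ of the bundle $\mathcal E=\mathcal O(1)\boxtimes q^*\mathcal O(1)\boxtimes p^*Q$ on $\P^\ell\times Y\times Y$. This bundle has rank $k$, is globally generated, and
\begin{equation}\label{chern}
c_k(\mathcal E)=\sum_{j=0}^k\big(H+q^*\omega(y)\big)^j\,p^*\omega(y')^{k-j}.
\end{equation}
A \emph{cycle} for $w\in(\P^\ell)^{\Z/n}$ is a solution $y\in Y^{\Z/n}$ of the equations $\Xi(w_t,y_t,y_{t+1})=0$. For $w_t\in G$, these read $p(y_{t+1})=w_tq(y_t)$. A cycle for $A$ is a cycle for the constant sequence. Let $L_y$ be the derivative of this square system with respect to $y$. We scale a Hermitian metric on $\mathcal E$ so that $\|L_y\|\le1$ always holds. A cycle is \emph{regular} if it avoids $Z$ and $L_y$ is invertible.

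We use B\'ezout's theorem in the following form. If a globally generated bundle has rank equal to the dimension of the base, then the number of isolated zeros of a section is at most the top Chern number. Indeed, these zeros persist under perturbation, and a generic section is transverse. By \eqref{chern}, each $w$ therefore has at most $N_n$ isolated cycles. Regular cycles for $A$ give points of $\Per_n$, and points of $\Per_n$ give isolated cycles.

\section{Generic orbits are in general position}
This section contains the algebraic part of the proof. A non-empty set $K\subset\Z/n$ is called a set of \emph{cuts}. Removing the bonds $(c,c+1)$, $c\in K$, divides $\Z/n$ into intervals, called \emph{blocks}.

\begin{lemma}\label{area}
Let $w:\P^1\to(\P^\ell)^{\Z/n}$ be such that $w_t$ parametrizes a line for $t\in K$ and is constant for $t\notin K$. Let $\Gamma$ be the closure of the set of $(\xi,y)$ such that $y$ is a regular cycle for $w(\xi)$. Then $\int_\Gamma\Omega_t\lesssim\lambda^n\kappa^{\dist(t,K)}$.
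\end{lemma}
\begin{proof}
The integral counts the points of the curve $\Gamma$ where $y_t$ lies on a generic hyperplane. They are regular cycles, hence isolated solutions in $\P^1\times Y^n$. So it is enough to bound the product of $\Omega_t$ with the $n$ classes \eqref{chern}, in which $H$ appears only at the cuts. A non-zero term takes one factor $H$ from some cut $c$, and has degree $k$ in each copy of $Y$. This forces the sites $c+1,\dots,t-1$ to contribute the same number $\lambda_j$, and the sites $t+1,\dots,c$ to contribute $\lambda_{j-1}$. One of $j$ and $j-1$ differs from $s$, so the term is $\lesssim\lambda^n\kappa^{\dist(t,c)}$. Now sum over $j$ and $c$.
\end{proof}

For $J=[a,b]$, define a positive measure on $\Sigma_J^\circ$ by
$$\mu_J:=\lambda^{-|J|}\,p^*\omega^{k-s}(y_a)\wedge q^*\omega^s(y_b).$$
Its mass is $\lambda_s(g^{|J|})/\lambda^{|J|}\le1$.

\begin{lemma}\label{crofton}
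Let $w_t=A$ for $t\notin K$, and let the $w_c$, $c\in K$, be independent with law $\vol$. The expected number of regular cycles for $w$ in a Borel set $B\subset Y^n$ is at most
$\lambda^n\big((\bigotimes_J\mu_J)(B)+k\kappa^n\big)$, where $J$ runs over the blocks.
\end{lemma}
\begin{proof}
The variety $\{(w,x,x'):wx\wedge x'=0\}$ is a projective bundle over $\P^k\times\P^k$. Integrating $\vol$ along its fibres gives a smooth closed form $\Theta$, the average of the graphs of the maps $w$. It is cohomologous to the diagonal and invariant under $U(k+1)^2$, so $\Theta=\sum_j\omega^j(x)\wedge\omega^{k-j}(x')$. By Fubini's theorem, the expected number of cycles in $B$ that avoid $Z$ is the integral of $\bigwedge_{c\in K}\Theta(q(y_c),p(y_{c+1}))$ over $B\cap\prod\Sigma_J^\circ$. Each block has dimension $k$, so only the terms with the same $j$ at all cuts survive. The term $j=s$ is $\lambda^n\bigotimes\mu_J$. Each of the others has mass $\prod_J\lambda_j(g^{|J|})\le\lambda_j^n$.
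\end{proof}

\step{An open set of hyperbolic parameters.}
Put $Z_1=Z$, and let $Z_{i+1}$ be a generic hyperplane section of $Z_i$. Thus $Z_{k+1}=\varnothing$. Let $e(y)$ be the number of indices $i$ with $y\in Z_i$. The next lemma refines the examples of \cite{V1} by using complete flags.

\begin{lemma}\label{horse}
There are a non-empty open set $U\subset G$ and $c>0$ such that, for $A\in U$:
\begin{enumerate}
\item every finite chain satisfies $\sum_te(y_t)\le k$;
\item there are exactly $N_n$ cycles of length $n$, and they satisfy $\|\det L_y\|\ge c^n$ and $d(y_t,Z)\ge c$.
\end{enumerate}
On a non-empty open subset of $\Aff(\C^k)$, at least $\lambda^n$ cycles satisfy the inequalities of point 2.
\end{lemma}
\begin{proof}
Let $D=\operatorname{diag}(1,\eps,\dots,\eps^k)$ and $A=BDB'$, with $B,B'\in G$ generic. Put $p'=B^{-1}p$ and $q'=B'q$. The equations become $p'(y_{t+1})=Dq'(y_t)$. Define
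$$E_j=\{x_0=\dots=x_{j-1}=0\},\qquad F_j=\{x_{j+1}=\dots=x_k=0\},$$
and $Y_{ij}=p'^{-1}(F_i)\cap q'^{-1}(E_j)$. By Kleiman's transversality theorem, $Y_{ij}$ is empty for $i<j$ and misses $Z_m$ for $m>i-j$. Moreover, $Y_{jj}$ consists of $\lambda_j$ transverse intersection points. The $j$-th coordinates of $p'$ and $q'$ do not vanish at these points, because $Y_{j-1,j}=Y_{j,j+1}=\varnothing$.

If $x'=Dx$, then $x_ix'_j=\eps^{j-i}x'_ix_j$ for $i<j$. So, as $\eps\to0$, the graph of $D$ enters every neighbourhood of $\bigcup_jE_j\times F_j$. For small $\eps$, we can therefore give each bond $(t,t+1)$ of a chain an index $j_t$, in such a way that $y_t$ lies in a prescribed neighbourhood of $Y_{j_{t-1}j_t}$. Before the first site we use the index $k$, and after the last one the index $0$. Then $0\le e(y_t)\le j_{t-1}-j_t$, which proves point 1.

Along a cycle, $j_t$ must be a constant $j$, and each $y_t$ is near a point $a_t\in Y_{jj}$. In the chart $x_j=1$, write $x^-=(x_i)_{i<j}$ and $x^+=(x_i)_{i>j}$. By transversality, $v=(q'^-,p'^+)$ is a coordinate system centred at $a_t$. The equations read
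$$q'^-(y_t)=D_-\,p'^-(y_{t+1}),\qquad p'^+(y_t)=D_+\,q'^+(y_{t-1}),$$
where $D_\pm$ are diagonal matrices of norm at most $\eps$. They have the form $v=\Phi(v)$, with $\Phi$ and its derivative of size $O(\eps)$ for the sup norm. Hence each itinerary $(a_t)$ is followed by exactly one cycle, at which $|\det(\mathrm{Id}-\Phi')|\ge2^{-kn}$. This proves point 2. Once $\eps$ is fixed, all these estimates survive a small perturbation of $A$, uniformly in $n$.

For the affine group, choose coordinates in which the hyperplane at infinity is $\{x_s=0\}$. Then $D$ is affine, and affine maps $B,B'$ suffice to put $F_s$ and $E_s$ in general position. So $Y_{ss}$ consists of $\lambda$ transverse points outside $Z$, with images in $\C^k$. The contraction argument applies with $j=s$.
\end{proof}

\begin{remark}\label{sharp}
The construction of $U$ does not use the hypothesis on the degrees, and it applies to itineraries indexed by $\Z$. For $A\in U$, it embeds in $\Sigma_\Z^\circ$ disjoint full shifts on $\lambda_0,\dots,\lambda_k$ symbols. If the largest degree is attained twice, then $g$ has two measures of maximal entropy.
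\end{remark}

Let $G_n\subset G^{\Z/n}$ be the set of $w$ all of whose cycles are regular. It is Zariski open, because $Y$ is projective. Above $G_n$ the cycles form a proper \'etale family, that is, a finite covering. Its degree is $N_n$ by Lemma \ref{horse}.

\begin{proposition}\label{general}
For $A$ outside a countable union of proper algebraic subsets of $G$, the following holds.
\begin{enumerate}
\item The constant sequence $A$ belongs to every $G_n$. So $\#\Per_n=N_n$.
\item Every $S$-invariant measure on $\Sigma$ is carried by $\Sigma_\Z^\circ$.
\item For finite $J$, the variety $\Sigma_J$ is irreducible of dimension $k$.
\item For $J=[-m,m]$ and $\Omega_J=\sum_{t\in J}\Omega_t$,
$$\int_{\Sigma_J}\Omega_J^k\lesssim m^k\lambda^{2m},\qquad\int_{\Sigma_J}\Omega_0\wedge\Omega_J^{k-1}\lesssim m^k\lambda^{2m}\kappa^m.$$
\end{enumerate}
\end{proposition}
\begin{proof}
For each length, the condition $A\in G_n$ and the condition that all chains satisfy $\sum e(y_t)\le k$ are Zariski open. They hold on $U$. We impose all of them. This gives point 1, and point 2 follows by Poincar\'e recurrence.

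Let $V\subset\Sigma_J$ be irreducible of positive dimension. Some coordinate $y_t$ is not constant on $V$, so its image meets every hyperplane section. By the choice of the $Z_i$, the variety $V$ contains a hypersurface on which the generic value of $\sum e(y_t)$ is larger than on $V$. By induction, this generic value on $V$ is at most $k-\dim V$. Every component of $\Sigma_J$ has dimension at least $k$, so it meets $\Sigma_J^\circ$. This proves point 3.

The class of $\Sigma_J$ is thus the product of the classes \eqref{chern} with $H=0$. Intersect it with $\prod\Omega_t^{e_t}$, where $\sum e_t=k$. Only one term survives. Its indices satisfy $j_t=j_{t-1}-e_t$ and decrease from $k$ to $0$. Each site with $e_t=0$ contributes $\lambda_{j_t}$, and at most $k$ other sites contribute a bounded factor. If $e_0\ge1$, then either $j_t>s$ for all $t<0$, or $j_t<s$ for all $t\ge0$. Point 4 follows.
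\end{proof}

\section{Periodic points in the generic case}
In this section and the next one, $W$ is either $G$ or $\Aff(\C^k)$. Its closure $\overline W$ is a linear subspace of $\P^\ell$. We prove points 1 and 2 of Theorem \ref{main}.

\step{A lower bound for the Jacobians.}
Normalize $P$ so that $\|P\|\le1$. For a regular cycle of length $n$, put
$$u(y):=\log\|\det L_y\|+\sum_t\log\|P(p(y_t))\|.$$
All the terms are non-positive.

\begin{proposition}\label{disc}
For $A$ outside a pluripolar subset of $W$, there are sets $\Pc_n$ of $\lambda^n$ regular cycles of length $n$ such that
$$M_n:=\frac1{n\lambda^n}\sum_{y\in\Pc_n}|u(y)|\quad\text{satisfies}\quad M_n=O(n^2)\ \text{ and }\ \liminf M_n<\infty.$$
\end{proposition}
\begin{proof}
Let $V_n\subset\overline W\times Y^n$ be the closure of the set of $(A,y)$ with $y$ a regular cycle for $A$, and let $\pi:V_n\to\overline W$ be the projection. Above a dense Zariski open set $W_n\subset W$, it is an unramified covering made of regular cycles. Its degree lies between $\lambda^n$ and $N_n$, by Lemma \ref{horse}. On $W_n$, define
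$$\psi_n(A):=\frac1{n\lambda^n}\max_{\Pc}\sum_{y\in\Pc}u(y)\le0,$$
where $\Pc$ runs over the subsets of $\pi^{-1}(A)$ with $\lambda^n$ elements.

On $\pi^{-1}(W_n)$, the function $u$ is the logarithm of the norm of a non-vanishing holomorphic section of a line bundle. The curvature of this bundle is a sum of $n$ copies of a fixed form in $(A,y_t,y_{t+1})$. So $dd^cu\ge-\beta$, with $\beta=C(nH+\sum\Omega_t)$. The positive closed current $R_n=(n\lambda^n)^{-1}\pi_*\beta$ is smooth on $W_n$. Its mass $m_n$ is its integral on a generic line. It is bounded, by Lemma \ref{area} with $K=\Z/n$. Write $R_n=m_nH+dd^cv_n$ with $\max v_n=0$. The functions $v_n$ are bounded in $L^1$.

Locally on $W_n$, the function $\psi_n$ is a maximum of functions whose $dd^c$ is at least $-R_n$. So $\psi'_n:=\psi_n+v_n$ is $m_nH$-plurisubharmonic. Being non-positive, it extends to $\overline W$. By Lemma \ref{horse}, the $\psi_n$ are uniformly bounded almost everywhere on a fixed open set. Hence the $\psi_n'$ are bounded in $L^1(\overline W)$.

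It follows that $\sum n^{-2}\psi'_n$ is quasi-plurisubharmonic. So is the upper regularization of $\limsup\psi'_n$, which equals $\limsup\psi'_n$ outside a pluripolar set \cite{BT}. Thus $\sum n^{-2}\psi_n'$ and $\limsup\psi_n'$ are finite outside a pluripolar set. We add to this set the complements of the $W_n$, and conclude from $\psi_n\ge\psi'_n$.
\end{proof}

From now on such an $A$ is fixed, and constants may depend on it. Let $\mathbf P_n$ be the uniform probability measure on $\Pc_n$. We regard it as a measure on $Y^{\Z/n}$ or on $\Sigma$.

Near a cycle $y$ for $A$, we use charts centred at the $y_t$ and trivializations of $\mathcal E$ obtained from fixed finite atlases. The equations become $F(w,v)=0$, with $v\in\C^{kn}$ and $F(A,0)=0$. Each equation involves only two consecutive sites. Hence, for Euclidean norms,
\begin{equation}\label{local}
\|D_vF(w,v)-D_vF(A,0)\|\lesssim\|v\|+|w-A|,\qquad\|F(w,0)\|\lesssim\sqrt n\,|w-A|,
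\end{equation}
where $|w-A|=\max_t\dist(w_t,A)$. If $y$ is regular, then $\|L_y^{-1}\|\le e^{-u(y)}$. Apply the contraction principle to $v\mapsto v-D_vF(A,0)^{-1}F(w,v)$. For a small constant $c>0$, it shows that $y$ has a holomorphic continuation $y(w)$ with
\begin{equation}\label{newton}
d(y_t(w),y_t)\le\theta^n\quad\text{for}\quad|w-A|\le r(y):=c\,n^{-1}\theta^ne^{2u(y)}.
\end{equation}

\step{Cutting the periodic orbits.}
Let $\mu,\mu'$ be probability measures on $Y^J$, where $J$ is $\Z/n$ or an interval of length $n$. We write $\mu\approx_K\mu'$ if there is a coupling $(y,y')$ of $\mu$ and $\mu'$ such that
$$\E\,d(y_t,y'_t)\lesssim n^2\theta^{\dist(t,K)}\quad\text{for all }t\in J.$$
Couplings can be composed, so a bounded number of such relations can be chained. The following is the key estimate.

\begin{proposition}\label{cut}
The $\mu_J$ are probability measures. For every set of cuts $K\subset\Z/n$, we have $\mathbf P_n\approx_K\bigotimes_J\mu_J$, where $J$ runs over the blocks.
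\end{proposition}
\begin{proof}
Identify the standard affine chart of $\P^\ell$ centred at $A$ with $\C^\ell$. Let $z=(z_c)_{c\in K}$ have law $\vol^{\otimes K}$, and put $|z|=\max|z_c|$. This law is invariant under $z\mapsto e^{i\phi}z$. For $\xi\in\C$, let $w_c(\xi)=\xi z_c/|z|$ if $c\in K$, and $w_t(\xi)=A$ if $t\notin K$.

The regular cycles form a variety which is \'etale over $G^K$, hence a finite covering over a dense Zariski open set. Almost surely, $w(\xi)$ lies in that set for all but finitely many $\xi$. By rotation invariance, it almost surely does so for all real $\xi>0$. Each $y\in\Pc_n$ then continues along this half-line to regular cycles $y(\xi)$, and distinct cycles stay distinct.

Take $y$ uniform in $\Pc_n$ and independent of $z$, and put $y'=y(|z|)$. Given $z$, the cycle $y'$ is uniform in a set of $\lambda^n$ regular cycles. By Lemma \ref{crofton}, the probability that $y'\in B$ is at most $(\bigotimes\mu_J)(B)+k\kappa^n$. Taking $B=Y^n$ and many blocks of the same length shows that each $\mu_J$ has mass $1$. The law of $y'$ is therefore within $O(\kappa^n)$ of $\bigotimes\mu_J$ in total variation. So it is enough to estimate $d(y_t,y_t')$.

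By \eqref{newton} and the Cauchy--Schwarz inequality,
$$d(y_t,y'_t)\le\theta^n+\Big(\log^+\frac{|z|}{r(y)}\Big)^{1/2}\Big(\int_0^\infty\|\partial_\xi y_t(\xi)\|^2\,\xi\,d\xi\Big)^{1/2}.$$
The logarithm has expectation $\lesssim n+nM_n\lesssim n^3$. To estimate the integral, average it over $y$ and over the rotations of $z$. In polar coordinates, the result is $\lesssim\lambda^{-n}\int_\Gamma\Omega_t$, where $\Gamma$ is the curve of Lemma \ref{area}. It is thus $\lesssim\kappa^{\dist(t,K)}$. A second application of the Cauchy--Schwarz inequality ends the proof.
\end{proof}

For a measure on $\Sigma$, the subscript $J$ denotes its marginal on $Y^J$. We write $\partial J$ for the set of endpoints of $J$.

\begin{proposition}\label{limit}
The measures $\mathbf P_n$ converge to an $S$-invariant measure $\hn$ on $\Sigma$. If $|J|=n$, then
\begin{equation}\label{one}
\hn_J\approx_{\partial J}\mu_J\approx_{\partial J}(\mathbf P_n)_J.
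\end{equation}
If $J$ is the disjoint union of two intervals $J_1$ and $J_2$, then
\begin{equation}\label{two}
\hn_J\approx_{\partial J_1\cup\partial J_2}\hn_{J_1}\otimes\hn_{J_2}.
\end{equation}
\end{proposition}
\begin{proof}
For $N\ge4n$, enlarge $J$ by $\lfloor N/4\rfloor$ sites on each side to get an interval $J'$. Cut the cycles of lengths $N$ and $N+1$ at the ends of $J'$, and compare both with $\mu_{J'}$. This couples $(\mathbf P_N)_J$ and $(\mathbf P_{N+1})_J$ with mean error $\lesssim N^2\theta^{N/4}$ at each site. The sum of these errors over $N\ge4n$ is $\lesssim n^2\theta^n$. Hence the limit exists, and $\hn_J\approx_{\partial J}(\mathbf P_{4n})_J$. It is invariant, because $\Pc_n$ contains all but $O(\kappa^n\lambda^n)$ of the isolated cycles.

Cutting $\mathbf P_{4n}$ and $\mathbf P_n$ at the ends of $J$ gives \eqref{one}. Cutting $\mathbf P_n$ into $J_1$ and $J_2$, and applying \eqref{one} to $J$, $J_1$ and $J_2$, gives \eqref{two}.
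\end{proof}

Let $\nu$ be the law of $p(y_0)$ under $\hn$. Take $J$ centred at $t$ in \eqref{one}. We obtain a coupling of $y\sim\mathbf P_n$ and $x\sim\nu$ such that
\begin{equation}\label{wass}
\E\dist(p(y_t),x)\lesssim n^2\kappa^{n/4}.
\end{equation}
Since $\lambda^n\le\#\Per_n\le N_n$, Jensen's inequality gives the estimate in point 1 of Theorem \ref{main}. The exact count is in Proposition \ref{general}.

The function $\log\|P\|$ is upper semicontinuous. Averaging \eqref{wass} over $t$ therefore gives $\int\log\|P\|\,d\nu\ge-\liminf M_n>-\infty$. Hence $\nu$ is $g$-invariant and adapted, and $\hn$ is its natural extension.

\begin{remark}\label{green}
By \eqref{one}, $\nu$ is the limit of the laws of $p(y_0)$ under $\mu_{[-n,n-1]}$. These are the pointwise products $\lambda^{-2n}(g^n)^*(A_*\omega^s)\wedge(g^n)_*\omega^{k-s}$, taken where both currents are smooth. Suppose that the normalized currents converge in the Hartogs sense to wedgeable currents $T^\pm$, as \cite[Theorem 1]{V1} ensures for generic $A$. Then their products in the sense of super-potentials converge to $T^+\wedge T^-$ \cite[Proposition 4.2.6]{DS2}. These products agree with the pointwise ones, since the latter already have mass $1$. So $\nu=T^+\wedge T^-$.
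\end{remark}

\step{Mixing and the Bernoulli property.}
Let $m$ be the largest of the gaps $t_{i+1}-t_i$. Apply \eqref{two} to $J=[t_0-m,t_r+m]$, split in the middle of that gap. Every $t_i$ is at distance at least $m/2-1$ from the endpoints. So the integral in point 2 is a product of two integrals of the same type, up to an error $\lesssim(m^2\kappa^{m/4})^\alpha\prod\|\varphi_i\|_{\mathcal C^\alpha}$. The estimate follows by induction on $r$.

Write $\hn_m$ for $\hn_{[1,m]}$. For two measures on $Y^m$, let $\bar d$ be the infimum of $\frac1m\sum_t\E\,d(y_t,y_t')$ over their couplings. Since $d$ is bounded, \eqref{one} and \eqref{two} give, for $m\ge2$,
\begin{equation}\label{dbar}
\bar d(\hn_m,\mu_{[1,m]})\lesssim\frac{\log m}m,\qquad\bar d(\hn_{2m},\hn_m\otimes\hn_m)\lesssim\frac{\log m}m.
\end{equation}
By summation, $\bar d(\hn_{2^jm},\hn_m^{\otimes2^j})\lesssim(\log m)/m$, uniformly in $j$. Code $\hn$ by a finite partition of $Y$ whose boundaries have measure zero. The Ornstein distance between this process and the concatenation of its independent $m$-blocks then tends to $0$ as $m\to\infty$. Such almost block independent processes are Bernoulli \cite{Sh}. An increasing union of Bernoulli factors is Bernoulli \cite{Or}, so $\hn$ is Bernoulli.

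\section{Entropy and hyperbolicity in the generic case}
We now prove points 3 and 4 of Theorem \ref{main}.

\step{Computation of the entropy.}
We first show that cycles with a large Jacobian do not cluster. As in Yomdin's work \cite{Yo}, the idea is to apply B\'ezout's theorem to a Taylor polynomial. Put $b=n^{1/3}$ and $\rho=e^{-b}$.

\begin{lemma}\label{cluster}
A product of $n$ subsets of $Y$ of diameter $O(\rho)$ contains at most $e^{o(n)}$ cycles for $A$ with $\|\det L_y\|\ge e^{-n\log n}$.
\end{lemma}
\begin{proof}
Centre the coordinates at one such cycle, and write $F=F(A,\cdot)$. The number $m$ of singular values of $DF(0)$ smaller than $\rho^{1/3}$ satisfies $m\lesssim n^{2/3}\log n$. After unitary changes of coordinates, we have $v=(v',v'')$, $F=(F',F'')$ and $DF(0)=L'\oplus L''$, with $v''\in\C^m$ and $\|L'^{-1}\|\le\rho^{-1/3}$.

Let $R=\rho^{1/2}$ and $\|v''\|\le R$. By \eqref{local}, the map $v'\mapsto v'-L'^{-1}F'(v',v'')$ is a contraction of the ball $\|v'\|\le R$, for large $n$. Its fixed point $h(v'')$ is holomorphic in $v''$. The map $\Phi(\zeta)=F''(h(R\zeta),R\zeta)$ is bounded by $1$ on the unit ball of $\C^m$.

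Our cycles satisfy $\|v\|\lesssim\sqrt n\rho$, so they give distinct zeros of $\Phi$ of norm less than $1/4$. At such a zero $\zeta_0$, the matrix $R\,D\Phi^{-1}$ is a block of $DF^{-1}$. Hence $\|D\Phi(\zeta_0)^{-1}\|\le e^{n^2}$. On the ball of radius $1/2$, Cauchy's inequalities bound $D^2\Phi$ independently of $m$. With $r=e^{-2n^2}$, we get
$$\|\Phi(\zeta)\|\ge\tfrac12e^{-n^2}\|\zeta-\zeta_0\|\quad\text{for }\|\zeta-\zeta_0\|\le2r.$$
In particular, the balls $B(\zeta_0,r)$ are disjoint. On the ball of radius $1/2$, the Taylor polynomial of $\Phi$ of degree $n^3$ differs from $\Phi$ by at most $2^{-n^3}$. By Rouch\'e's theorem, it has an isolated zero in each $B(\zeta_0,r)$. So there are at most $n^{3m}=e^{o(n)}$ such balls.
\end{proof}

Embed $Y$ smoothly in a Euclidean space, and partition it by a uniformly translated grid of mesh $\rho$. There are $e^{O(b)}$ cells, and two points are separated with probability $\lesssim d(y,y')/\rho$. For a measure $\mu$ on $Y^m$, let $\Hc(\mu)$ be the entropy of the product partition, averaged over the translation.

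Suppose that $\mu\approx_K\mu'$, with $\#K\le4$ and $m\ge n$. If $C$ is large, then with probability at least $1-1/m$ the coupled sequences lie in the same cells at all sites farther than $C(b+\log m)$ from $K$. Each site carries entropy $O(b)$, so
$$|\Hc(\mu)-\Hc(\mu')|\lesssim b(b+\log m).$$
We apply this to \eqref{two} with $|J_1|=|J_2|=2^jn$, sum over $j$, and then use \eqref{one}:
$$h(\hn)\ge\lim_{j\to\infty}\frac{\Hc(\hn_{2^jn})}{2^jn}\ge\frac{\Hc(\hn_n)-O(b^2)}n\ge\frac{\Hc(\mathbf P_n)}n-o(1).$$
Let $n\to\infty$ along a sequence on which $M_n$ is bounded. By Markov's inequality, a proportion $1-o(1)$ of $\Pc_n$ satisfies the hypothesis of Lemma \ref{cluster}. Thus $\Hc(\mathbf P_n)\ge n\log\lambda-o(n)$. With the upper bound of \cite{DS1}, this gives $h(\nu)=\log\lambda$ and $d_s(g)=\lambda$.

De Th\'elin's theorem \cite[Corollaire 3]{DT} concerns an ergodic adapted measure of entropy $\log d_s$, where $d_s$ is strictly dominant. It states that $\chi_s\ge\frac12\log(d_s/d_{s-1})$ and $\chi_{s+1}\le\frac12\log(d_{s+1}/d_s)$. Since $d_j(g)\le\lambda_j$, the bounds of point 3 follow. The exponents are finite, because $\|Dg^{\pm1}\|\lesssim\|P\|^{-C}$ for some $C$.

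\step{Analytic subsets.}
Suppose that $\nu$ charges a proper subvariety. Choose an irreducible one, $V$, of minimal dimension $v$. For large $n$, mixing gives $\nu(V\cap g^{-n}V)>0$. By minimality, $V\cap g^{-n}V$ then contains a dense Zariski open subset of $V$, and has measure $\nu(V)$. Mixing now gives $\nu(V)=1$. So $g$ induces a dominant rational self-map of $V$. Since $V\not\subset\{P=0\}$, each $g^n$ is a local biholomorphism of $\P^k$ at a generic point of $V$. Near such a point, $g^{-n}V=V$.

The $j$-th degree of $g^n|_V$ counts the points $x\in V\cap L$ with $g^n(x)\in L'$, where $L$ and $L'$ are generic linear subspaces of codimensions $v-j$ and $j$. These points give isolated intersections of the graph of $g^n$ with $(V\cap L)\times L'$, and also with $L\times(V\cap L')$. By B\'ezout's theorem, $d_j(g|_V)\le\min(\lambda_j,\lambda_{j+k-v})<\lambda$. The bound of \cite{DS1} on a desingularization of $V$ then contradicts $h(\nu)=\log\lambda$.

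\step{Multipliers.}
Put $\Lambda_i=\chi_1+\dots+\chi_i$. By Birkhoff's theorem for $\log\|P\|$, there is $C_0$ with the following property. For $\nu$-almost every $x$ and all large $m$, the map $g^m$ is holomorphic on $B(x,e^{-C_0m})$, with values in a chart. Take $C_1$ large. By Oseledets' theorem and Cauchy's inequalities,
\begin{equation}\label{ose}
\textstyle\|\bigwedge^iDg^m(x')\|=e^{m\Lambda_i+o(m)}\quad\text{for all $i$ and all }x'\in B(x,e^{-C_1m}).
\end{equation}
Fix an integer $r\ge3$ with $\kappa^{1/5}<e^{-3C_1/r}$. Divide the period $n$ into $r$ intervals of length $n/r+O(1)$. Let $B_1,\dots,B_r$ be the derivatives of the iterates of $g$ along these intervals, with indices modulo $r$. We apply \eqref{wass} and Markov's inequality at the $r$ initial instants. For a proportion $1-o(1)$ of $\Pc_n$, all the $B_j$ and all the products $B_{j+1}B_j$ then satisfy \eqref{ose}.

We conclude with a simple case of the avalanche principle \cite{GS}. Suppose that $\chi_i>\chi_{i+1}$ or $i=k$. Then $\bigwedge^iB_j/\|\bigwedge^iB_j\|$ is exponentially close to an operator $\Pi_j$ of rank one and norm one, and $\|\Pi_{j+1}\Pi_j\|=e^{o(n)}$. For such operators, $|\operatorname{tr}(\Pi_r\cdots\Pi_1)|=\prod_j\|\Pi_{j+1}\Pi_j\|$. Hence $|\operatorname{tr}\bigwedge^iDg^n|=e^{n\Lambda_i+o(n)}$, and
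$$\log|\alpha_1\cdots\alpha_i|\ge n\Lambda_i-o(n).$$
The left side is concave in $i$, and $\Lambda_i$ is affine between two gaps of the spectrum. So the inequality holds for every $i$. The reverse inequality follows from $|\alpha_1\cdots\alpha_i|\le\prod_j\|\bigwedge^iB_j\|$. This proves point 4.

\section{Uniqueness in the generic case}
Here $W=G$, and $A$ also satisfies Proposition \ref{general}. By point 2 of that proposition, the invariant measures of $S$ are exactly the natural extensions of those of $g$. By ergodic decomposition, it is enough to show that an ergodic measure $\sigma$ on $\Sigma$ of entropy $\log\lambda$ equals $\hn$.

\step{Most chains are rigid.}
Fix a small $\eps>0$. In $\Sigma_{[-m,m]}$, let $B(x,r)$ be the closed ball for the distance $\max_td(x_t,y_t)$. We call $x$ \emph{rigid} if, for every compact connected set $\mathcal K\subset B(x,4\eps)$, the image of $\mathcal K$ under $y\mapsto y_0$ has diameter less than $\eps$. This is an open condition, and it persists when the chain is extended. The next lemma refines Gromov's volume argument \cite{Gr}.

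\begin{lemma}\label{rigid}
The non-rigid chains are covered by $O_\eps(m^k\lambda^{2m}\kappa^{m/4})$ balls of radius $12\eps$.
\end{lemma}
\begin{proof}
Let $x$ be non-rigid, with a corresponding set $\mathcal K$. Let $V$ be the open ball of radius $6\eps$ around $x$. With $J=[-m,m]$, put $v=\int_V\Omega_J^k$ and $a=\int_V\Omega_0\wedge\Omega_J^{k-1}$. We claim that $av^3\gtrsim1$.

We work in a product of charts, and use Lelong's inequality. It says that if $h$ is holomorphic on an analytic subset of pure dimension $j$ of a Euclidean ball of radius $r$, and this subset contains the centre $o$, then $\int|h|^2\ge c_jr^{2j}|h(o)|^2$. The constant does not depend on the ambient dimension. In particular, $v\gtrsim1$.

Choose a coordinate $z$ of $y_0$ such that $z(\mathcal K)$ has diameter $\gtrsim1$. By Proposition \ref{general}, the fibres of $z$ have pure dimension $k-1$. Each fibre that meets $B(x,5\eps)$ has volume $\gtrsim1$ in $V$. By slicing, the compact set $z(B(x,5\eps))$ lies in an open set $O\subset\C$ of area $\lesssim a$.

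Let $y\in\mathcal K$ and $\eta=C\sqrt{av}$, with $C$ large. Take a smooth function $0\le\phi\le1$, supported in the disc $D(z(y),\eta)$, with $\phi(z(y))=1$ and $|\nabla\phi|\le2/\eta$. Define
$$h(z)=\frac1\pi\int_{\C\setminus O}\frac{\partial\phi/\partial\bar\zeta}{z-\zeta}\,d\mathrm{Leb}(\zeta).$$
This function is holomorphic on $O$. We have the classical bound $\int_O|z-\zeta|^{-1}d\mathrm{Leb}(\zeta)\lesssim\sqrt{\mathrm{Leb}(O)}$. So the Cauchy--Pompeiu formula gives $|h-\phi|\lesssim\sqrt a/\eta=1/(C\sqrt v)$. Lelong's inequality for $h\circ z$ at $y$ yields
$$1\lesssim\int_V\phi(z)^2\,\Omega_J^k+C^{-2}.$$
For large $C$, the part of $V$ above $D(z(y),\eta)$ thus has volume $\gtrsim1$. Since $z(\mathcal K)$ is connected, there are $\gtrsim1/\eta$ disjoint discs of this kind. Hence $v\gtrsim1/\eta$, which is the claim.

Now take a maximal family of non-rigid chains at mutual distances greater than $12\eps$. The corresponding sets $V_i$ are disjoint. The size of the family is
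$$\lesssim\sum_i(a_iv_i^3)^{1/4}\le\Big(\sum_ia_i\Big)^{1/4}\Big(\sum_iv_i\Big)^{3/4}.$$
We conclude by point 4 of Proposition \ref{general}.
\end{proof}

For $x\in\Sigma$, let $R(x)$ be the least $m$ such that $x|_{[-m,m]}$ is rigid. We call $x$ \emph{$(\eps,N)$-tame} if $R(S^tx)<\max(|t|,N)$ for all $t\in\Z$.

By ergodicity and the Brin--Katok theorem \cite{BK}, for each $\beta>0$ there is $\varrho>0$ such that, for $\sigma$-almost every $x$ and all large $n$,
\begin{equation}\label{bk}
\sigma\{y:\ d(y_t,x_t)\le\varrho\text{ for }1\le t\le n\}\le\lambda^{-n}e^{\beta n}.
\end{equation}
The same holds for negative times.

\begin{lemma}\label{tame}
For every small enough $\eps$, $\sigma$-almost every $x$ is $(\eps,N)$-tame for some $N$.
\end{lemma}
\begin{proof}
Take $\beta=|\log\kappa|/16$ and $24\eps\le\varrho$. Consider the points $x$ that satisfy \eqref{bk} for $n=2m+1$ and whose restriction to $[1,2m+1]$ is not rigid. By Lemma \ref{rigid}, they form a set of measure $\lesssim m^k\kappa^{m/8}$. By the Borel--Cantelli lemma, and the same argument for negative times, $R(S^tx)<|t|$ almost surely for all large $|t|$. By invariance of $\sigma$, the remaining values $R(S^tx)$ are almost surely finite.
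\end{proof}

\step{Deformation of cycles near a tame orbit.}

\begin{lemma}\label{deform}
Given $\eps$ and $N$, there is $\delta>0$ with the following property. Let $n\ge2N$ and $\{0,n\}\subset K\subset[0,n]$. Let $x\in\Sigma$ be such that $S^cx$ is $(\eps,N)$-tame for all $c\in K$, and $d(x_t,x_{t+n})\le\eps$ for $|t|\le N$. For $0\le\tau\le1$, let $y(\tau)$ be a continuous path of cycles of length $n$ for sequences $w(\tau)$. Assume that $|w(\tau)-A|\le\delta$, and that $w_t(\tau)=A$ for $t\notin K$.

If $d(y_t(0),x_t)\le\eps$ for $1\le t\le n$, then $d(y_t(\tau),y_t(0))<\eps$ for all $t$ and $\tau$.
\end{lemma}
\begin{proof}
A \emph{$\delta$-chain} is a solution of $p(y_{t+1})=w_tq(y_t)$ with $|w-A|\le\delta$. We choose $\delta$ so that the following holds: if a compact connected set of $\delta$-chains on $[-N,N]$ stays within $3\eps$ of a rigid chain, then its diameter at time $0$ is less than $\eps$. Such a $\delta$ exists. Otherwise, take a Hausdorff limit of counterexamples as $\delta\to0$. It is a compact connected set of true chains, of diameter at least $\eps$ at time $0$. It lies within $4\eps$ of one of the rigid chains, which is absurd.

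Suppose that the conclusion fails, and stop the path at the first $\tau$ for which $d(y_t(\tau),y_t(0))=\eps$ for some $t\in[1,n]$. Until then, the periodic sequences $y(\tau)$ stay within $3\eps$ of $x$ on $[1-N,n+N]$. If $\dist(t,K)\ge N$, then the window of radius $R(S^tx)$ around $t$ misses $K$. On this window the path consists of true chains, which contradicts rigidity. If $\dist(t,K)<N$, then $x$ is rigid on $[t-N,t+N]$, which contradicts the choice of $\delta$.
\end{proof}

The lemma yields a \emph{closing property}. Suppose that $x$ and $S^nx$ are $(\eps,N)$-tame and close enough in $\Sigma$, in terms of $\eps$ and $N$ only, with $n\ge2N$. Then some cycle for $A$ lies within $2\eps$ of $x$ on $[1,n]$.

Indeed, $x|_{[1,n]}$ is a cycle for $(A,\dots,A,w)$, for some $w$ within $\delta/2$ of $A$. The variety of all $(w,y)\in\P^\ell\times\Sigma_{[1,n]}$ with $\Xi(w,y_n,y_1)=0$ is a projective bundle over $\Sigma_{[1,n]}$, so it is irreducible. The condition $(A,\dots,A,w)\in G_n$ defines a Zariski open subset of it. This subset contains the points with $w=A$, so it is dense. After an arbitrarily small perturbation of $(w,x|_{[1,n]})$, we may therefore assume that the condition holds. Join $w$ to $A$ by a path in the $\delta$-ball along which it still holds. Lift this path to the covering of cycles, and apply Lemma \ref{deform} with $K=\{0,n\}$.

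\step{End of the proof of Theorem \ref{main}.}
Suppose that $\sigma\ne\hn$. Both are natural extensions, so their marginals at time $0$ differ. There are a $1$-Lipschitz function $\varphi$ on $Y$ and $\gamma>0$ such that
$$\int\varphi(y_0)\,d\hn=0,\qquad\int\varphi(y_0)\,d\sigma=3\gamma.$$
Call a chain of length $L$ \emph{deviant} if the average of $\varphi$ along it is at least $\gamma$. Let $\eta_L$ be the $\mu_{[1,L]}$-measure of the deviant chains. By \eqref{dbar} and the ergodicity of $\hn$, we have $\eta_L\to0$.

Choose $\eps\le\gamma/2$ as in Lemma \ref{tame}, then $N$ such that the $(\eps,N)$-tame points have measure greater than $0.9$. Let $\delta$ be given by Lemma \ref{deform}, and let $v_\delta\in(0,1]$ be the volume of a ball of radius $\delta$ in $\P^\ell$. Let $\mathcal D$ be the set of $x$ such that $x$ and $S^Lx$ are $(\eps,N)$-tame and $\frac1L\sum_{t=1}^L\varphi(x_t)\ge2\gamma$. We fix $L$ so large that
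\begin{equation}\label{choice}
\sigma(\mathcal D)>\tfrac12\quad\text{and}\quad2v_\delta^{-1}\max(\eta_L^{1/2},\kappa^L)\le e^{-2}.
\end{equation}
Given $n$, put $r=\lfloor n/L\rfloor$. The \emph{pattern} of $x$ is $T(x)=\{0\le j<r:S^{jL}x\in\mathcal D\}$.

We first produce many cycles. Take $\eps'\le\eps/2$ such that \eqref{bk} holds with $\beta=1/L$ and $\varrho=4\eps'$. By Birkhoff's theorem for $S^L$ and Lemma \ref{tame}, there are integers $N',n_0$ and a set $\mathcal F$ of positive measure such that every $x\in\mathcal F$:
\begin{itemize}
\item is $(\eps,N)$-tame and $(\eps',N')$-tame;
\item satisfies \eqref{bk} and $\#T(x)\ge r/2$ for all $n\ge n_0$.
\end{itemize}
We may take the diameter of $\mathcal F$ as small as we wish. For infinitely many $n$, we have $\sigma(\mathcal F\cap S^{-n}\mathcal F)\ge\sigma(\mathcal F)^2/2$. By \eqref{bk}, this intersection contains $\gtrsim\lambda^ne^{-r}$ points whose mutual distances on $[1,n]$ exceed $4\eps'$. The closing property at scale $\eps'$ attaches to them distinct cycles $y(x)$ for $A$, each within $\eps$ of $x$ on $[1,n]$.

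Next we bound the number of these points with a given pattern $T$. Put
$$K=\{0,n\}\cup\{jL,(j+1)L:j\in T\}.$$
Modulo $n$, this is a set of at most $r+1$ cuts. Let $w\in G_n$ satisfy $|w-A|<\delta$ and $w_t=A$ for $t\notin K$. Join $A$ to $w$ by a path of such sequences. Lifting it sends the cycles $y(x)$ to distinct regular cycles for $w$. By Lemma \ref{deform}, each stays within $2\eps\le\gamma$ of its point $x$. So its blocks $[jL+1,(j+1)L]$, $j\in T$, are all deviant. These sequences $w$ form a set of probability at least $v_\delta^{r+1}$. By Lemma \ref{crofton}, the number of points with pattern $T$ is at most
$$v_\delta^{-r-1}\lambda^n\big(\eta_L^{r/2}+k\kappa^{rL}\big).$$
There are at most $2^r$ patterns. With \eqref{choice}, we get $\lambda^ne^{-r}\lesssim\lambda^ne^{-2r}$ for arbitrarily large $r$, which is absurd. Hence $\sigma=\hn$. \hfill$\Box$

\medskip\noindent\textbf{Questions.}
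The following points are not settled here. Do existence and equidistribution hold outside a countable union of algebraic subsets of $G$? Only Proposition \ref{disc} requires a larger exceptional set. Does point 5 hold for generic affine $A$? Finally, Vigny asks in \cite{V1} whether $\nu_A$ generically integrates all quasi-plurisubharmonic functions. We have obtained one of the consequences that motivated his question, the finiteness of the exponents, but not the property itself.

\end{document}
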